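\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\ext}{\operatorname{ext}}

\title{Sharp Thresholds for Clique Decompositions in Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $q\ge3$ and let $D=\binom n{q-2}p^{\binom q2-1}$, the typical number of copies of $K_q$ on an edge of a random graph of density $p$. We prove that a $K_q$-divisible random regular graph asymptotically almost surely has a $K_q$-decomposition once $D\ge(\frac{2q}{q+1}+\eps)\log n$. We also prove that $G(n,p)$ asymptotically almost surely has a $K_q$-packing with linear leave once $D\ge(\frac{q-1}{q+1}+\eps)\log n$. Both constants are best possible. This answers two questions of Yuster from 2007 for every clique size. The earlier results of Delcourt, Kelly and Postle require a density that is larger by a power of $n$.
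\end{abstract}

\section{Introduction}

A \emph{$K_q$-packing} of a graph is a family of edge-disjoint copies of $K_q$ in it. The uncovered edges form the \emph{leave}, and a packing with empty leave is a \emph{$K_q$-decomposition}. A graph with such a decomposition is \emph{$K_q$-divisible}: its degrees are multiples of $q-1$ and its number of edges is a multiple of $\binom q2$. Wilson~\cite{W75} showed that divisibility suffices for large complete graphs. Keevash~\cite{Ke} extended this to hypergraphs and to sufficiently dense quasirandom hosts, and further proofs came from iterative absorption~\cite{GKLO} and refined absorption~\cite{DP24}.

In a random graph one expects the last obstruction to a spanning structure to be local. For clique factors and hypergraph matchings, Johansson, Kahn and Vu~\cite{JKV} confirmed this up to a constant factor, and Kahn~\cite{Ka} found the sharp constant for matchings. For decompositions, the local obstruction is an edge that lies in no $K_q$. We show that it determines the threshold, including the constant.

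\subsection{Clique Packings and Decompositions of Random Graphs}

Write $G_{n,d}$ for the uniformly random $d$-regular graph on $[n]$, and a.a.s.\ for asymptotically almost surely. Yuster~\cite{Yu} made two conjectures about triangles.

\begin{conj}[Yuster]\label{c:1}
For $p\ge(1+\eps)\sqrt{(\log n)/n}$, a.a.s.\ some $K_3$-packing of $G(n,p)$ leaves at most $3n$ edges.
\end{conj}

\begin{conj}[Yuster]\label{c:2}
For $d\gg\sqrt{n\log n}$, a $K_3$-divisible $G_{n,d}$ is a.a.s.\ $K_3$-decomposable.
\end{conj}

He also asked for the corresponding thresholds for every $K_q$, with a leave of at most $qn$ edges in the binomial case. The natural parameter is
\[
D=D(p):=\binom n{q-2}p^{\binom q2-1},
\]
which has order $\log n$ when $p=n^{-2/(q+1)+o(1)}$. The closest earlier result is the following.

\begin{thm}[Delcourt, Kelly and Postle {\cite[Theorems 1.3--1.6]{DKP}}]\label{t:DKP}
Let $a=3$ if $q=3$ and $a=q+\frac12$ if $q\ge4$, and fix $\beta>0$. If $p\ge n^{-1/a+\beta}$, then a.a.s.\ $G(n,p)$ has a $K_q$-packing with leave of size at most $(q-2)n+O(1)$. If $d/n\ge n^{-1/a+\beta}$ and $G_{n,d}$ is $K_q$-divisible, then it is a.a.s.\ $K_q$-decomposable.
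\end{thm}

They also showed that, for $q\ge4$, absorbers of bounded size are too dense to reach the exponent $2/(q+1)$. Later progress concerns fractional decompositions. Mahabaduge and Simkin~\cite{MS} reached $p\ge n^{-4/11+o(1)}$ for triangles, Joos and Smith~\cite{JS} obtained the right exponent for all $q$, and Tran~\cite{Tr} showed that $D\ge C\log n$ suffices. Our results are for integral decompositions.

\begin{thm}\label{t:reg}
Fix $q\ge3$ and $c>0$. Suppose that $(q-1)\mid d$ and $q\mid dn$, and let $D=D(d/n)$.
\begin{enumerate}[(a),nosep]
\item If $c>\frac{2q}{q+1}$ and $D\ge c\log n$, then a.a.s.\ $G_{n,d}$ has a $K_q$-decomposition.
\item If $c<\frac{2q}{q+1}$ and $D=(c+o(1))\log n$, then a.a.s.\ some edge of $G_{n,d}$ lies in no $K_q$.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:bin}
Fix $q\ge3$ and $c>0$, and consider the smallest leave of a $K_q$-packing of $G(n,p)$.
\begin{enumerate}[(a),nosep]
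\item If $c>\frac{q-1}{q+1}$ and $D\ge c\log n$, then a.a.s.\ it has at most $(q-2)n+O(1)$ edges. If also $p\le\log^{-4}n$, then a.a.s.\ it has $(\frac{q-2}4+o(1))n$ edges.
\item If $c<\frac{q-1}{q+1}$ and $D=(c+o(1))\log n$, then a.a.s.\ it has $n^{2q/(q+1)-c+o(1)}$ edges.
\end{enumerate}
\end{thm}

The case $q=3$ contains Conjectures~\ref{c:1} and~\ref{c:2}.

\subsection{Prescribed Degrees}

The upper bounds follow from one statement about degree sequences.

\begin{thm}\label{t:deg}
Fix $q\ge3$ and $c,\eps>0$. Suppose that $p\le\log^{-4}n$ and $D\ge c\log n$. Let $G$ be a uniformly random graph with given degrees $d_v=(1\pm\log^{-2}n)np$, and let $b_v\in\{0,\dots,q-2\}$ be the residue of $d_v$ modulo $q-1$. Then a.a.s.\ $G$ has a $K_q$-packing whose leave has at most
\[
\tfrac12\textstyle\sum_v b_v+\eps n+n^{2q/(q+1)-c+\eps}
\]
edges. If $c>\frac{2q}{q+1}$ and $G$ is $K_q$-divisible, then it is a.a.s.\ $K_q$-decomposable.
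\end{thm}

\section{Proof Overview}

\subsection{Sprinkling Cliques}

Decomposability is not preserved by adding edges, but it is preserved by adding cliques. We therefore write $G=G_0+\partial R$, where $\partial R$ is the union of a packing $R$ that, given $G_0$, is uniformly random with its degrees. This is achieved by drawing $R$ from Shearer's measure~\cite{Sh} on the cliques of $G$. The nibble covers most of $G_0$, and we cut the remainder into small divisible graphs, called demands. Cliques of $R$ that we do not use need no further attention.

\subsection{Absorbing by Resampling}

Let $B$ be the union of a random part of $R$. We show that a uniformly random decomposition of $B$ uses the cliques at \emph{each} vertex about equally often. As a result, the law of $B$ hardly changes when a random clique is added or deleted, even a clique through a prescribed vertex. A bounded sequence of such moves then shows that the law hardly changes when a suitable random divisible graph is deleted. Combining this with the addition of cliques absorbs a demand. The sequence imitates a dense absorber, but only a sparse part of it is present at any time.

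The argument survives conditioning on an unlikely event, provided that a few more cliques are added. We apply it to the event that absorption fails, and so bound the probability of that event.

\subsection{Reaching the Sharp Constant}

A single attempt at a demand fails with probability $o(1)$. A bounded number of rounds makes the unabsorbed demands very sparse. We can then afford $\Omega(\log n)$ attempts for each, which allows a union bound. Thus any positive constant in $D=\Omega(\log n)$ suffices for absorption. The constants in our theorems come only from edges that lie in few cliques.

Several ideas are borrowed. Comparing two vertices by exchanging their stars goes back to~\cite{JKV,Ka}. The symmetry between a planted and a resampled solution is used as in~\cite{MNSZ}, and our entropy bound follows Linial and Luria~\cite{LL}. Anti-edges and the operator $\nabla$ are from~\cite{GKLO,DKP}. Summing an inequality along a sequence of moves is the comparison method of~\cite{DS}.

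\subsection{Outline of Paper}

Section~\ref{s:pre} collects tools, and Section~\ref{s:loc} describes $G$ locally. Section~\ref{s:spr} constructs $R$, and Section~\ref{s:dem} constructs the demands. Sections~\ref{s:flat} and~\ref{s:abs} develop the absorption argument. The main theorems are proved in Section~\ref{s:main}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation and Definitions}

Fix $q\ge3$, and put $m=\binom q2$ and $\ell=\log n$. A \emph{clique} is a copy of $K_q$, and the words packing, decomposable and divisible refer to $K_q$. Graphs are added as multigraphs, and $\partial M$ is the sum of the cliques of a packing $M$. The degree of $v$ in $M$ is the number of its cliques that contain $v$.

An \emph{extension} of a pair $e$ in a graph $H$ is a copy of $K_q-e$ in $H$ whose missing edge is $e$. The pair $e$ need not be an edge of $H$. The other $q-2$ vertices form the \emph{interior}. We write $\ext_H(e)$ for the number of extensions.

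We write $x\approx y$ for $x=(1\pm O(\ell^{-2}))y$, and $\kappa$ for a positive constant whose value may change. A \emph{host} is a graph on $[n]$ whose complement has maximum degree $O(n/\ell^3)$. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $O(n^{-A})$, where $A$ can be made as large as we like by adjusting the constants. We therefore freely take union bounds over $n^{O(1)}$ events, and use Markov's inequality to pass to conditional probabilities.

Most of the paper proves the following statement at the critical density.

\begin{thm}\label{t:tech}
Fix $\xi,\eps>0$ and let $D=\Theta(\ell)$. Let $G$ be a uniformly random subgraph of a host $\Gamma$ with given degrees $d_v\approx np$. Let $E$ be a graph with $\Delta(E)\le\ell$ that is edge-disjoint from $\Gamma$. Let $b_v$ be the residue of $\deg_{G+E}(v)$ modulo $q-1$, and let $Z$ count the edges $e$ of $G+E$ with $\ext_G(e)<2\xi D$.

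With probability $1-O(n^{-2})$, the graph $G+E$ has a packing whose leave has at most $\frac12\sum b_v+\eps n+O(Z)$ edges. If $Z=0$, this leave has maximum degree at most $\ell$. If moreover $G+E$ is divisible, it is empty.
\end{thm}

Until Section~\ref{s:deduce} we work in this setting, and we may assume that $\xi$ is small. Since $p=n^{-2/(q+1)+o(1)}$,
\begin{equation}\label{e:bal}
n^{i-2}p^{\binom i2-1}\ge n^\kappa\qquad(3\le i<q).
\end{equation}

\subsection{Probabilistic Tools}

Besides the inequalities of Chernoff, McDiarmid, Harris and Pinsker, we use the following.

\emph{Janson's inequality}~\cite[Theorem 2.14]{JLR}. Let $X$ count the members of a family of sets that lie in a binomial random set, and let $\mu=\EE X$. Let $\Delta$ be the expected number of ordered pairs of distinct intersecting members that are both counted. Then, for $0\le x\le1$,
\[
\PP[X\le(1-x)\mu]\le\exp\big(-\varphi(x)\mu^2/(\mu+\Delta)\big),\qquad\varphi(x)=x+(1-x)\log(1-x).
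\]

\emph{Factorial moments.} If $\EE\binom Xj\le\mu^j/j!$, then $\PP[X\ge j]\le(e\mu/j)^j$, and $\PP[X\ge y]\le(\mu/(y-j))^j$ for $y>j$.

\emph{Bounded dependence}~\cite{Ja}. A sum of $N$ indicators with a dependency graph of maximum degree less than $k$ deviates from its mean by $x$ with probability at most $2\exp(-2x^2/(kN))$.

\begin{lem}[Selection]\label{l:sel}
Suppose that each of a set of requests has a probability distribution on sets of $O(1)$ resources. Suppose that each resource is chosen with total probability at most $\rho=o(1)$, and lies in $\ell^{O(1)}$ members of a family of test sets. Then the requests can be assigned disjoint sets, from the supports of their distributions, so that each test set $Y$ contains $O(\rho|Y|+\ell^{1/2})$ assigned resources.
\end{lem}

\begin{proof}
Let the requests choose independently. It is a bad event for two given requests to choose intersecting sets. It is also a bad event for $y=\lceil10\rho|Y|+\ell^{1/2}\rceil$ given requests to choose sets that all meet a test set $Y$. Give a bad event involving $j$ requests the weight $2^j$ times its probability. The events involving a given request have total weight at most $O(\rho)+\ell^{O(1)}(2e/10)^{\ell^{1/2}-1}<1/2$. The asymmetric Lov\'asz Local Lemma applies with these weights.
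\end{proof}

\subsection{Matchings and Integral Decompositions}

We use the nibble with reserves of Delcourt and Postle~\cite{DP22}, in the following case of~\cite[Theorem 3.2]{DKP}.

\begin{thm}\label{t:nib}
There is $\alpha\in(0,1)$, depending only on $m$, such that the following holds for large $\Delta$. Let $\cG_1$ be an $m$-uniform hypergraph on a set $V$, with all degrees between $\Delta-\Delta^{5/6}$ and $\Delta$. Let $\cG_2$ be an $m$-uniform hypergraph whose edges each meet $V$ in exactly one vertex, with degrees at least $\Delta^{1-\alpha}$ on $V$ and at most $\Delta$ elsewhere. If all codegrees of $\cG_1\cup\cG_2$ are at most $\Delta^{5/6}$, then $\cG_1\cup\cG_2$ has a matching that covers $V$.
\end{thm}

We put $\sigma=\alpha/(10m)$ and $\delta=\ell^{-\sigma}$.

\begin{thm}[Graver and Jurkat~\cite{GJ}, Wilson~\cite{W73}]\label{t:int}
A divisible integer-weighted graph on at least $q+2$ vertices is an integer combination of cliques on its vertex set.
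\end{thm}

\subsection{Switchings}

\begin{lem}\label{l:sw}
Let $k\in\{2,q\}$. Let $X$ be a random $K_k$-packing of a host with given degrees $s_v$, chosen with probability proportional to $\prod_{T\in X}w_T$, where all $w_T\approx1$. Put $\Sigma=\sum s_v$, and suppose that $\max s_v=O(\Sigma/n)$ and $1\le\Sigma/n=O(np)$. Then every copy $T$ of $K_k$ in the host satisfies
\[
\PP[T\in X]\approx(k-1)!\,\Sigma^{1-k}\prod_{v\in T}s_v .
\]
\end{lem}

\begin{proof}
Let $T=\{a_1,\dots,a_k\}$. Let $\mathcal X_1$ consist of the packings that contain $T$, and $\mathcal X_0$ of those that cover no edge of $T$. A switching from $\mathcal X_1$ chooses $k$ members $T_i$ with marked vertices $x_i\in T_i$. It replaces $T,T_1,\dots,T_k$ by $\{x_1,\dots,x_k\}$ and the sets $T_i-x_i+a_i$. There are $\Sigma^k$ choices. The reverse operation on $\mathcal X_0$ chooses a member at each $a_i$ and an ordered member $(x_1,\dots,x_k)$, in $(k-1)!\,\Sigma\prod s_{a_i}$ ways.

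Each vertex lies in $O(n/\ell^3)$ pairs that are covered or outside the host, and a random member meets a given vertex set of this size with probability $O(\ell^{-3})$. So, in either direction, all but an $O(\ell^{-3})$ fraction of the choices give a packing of the opposite kind. Each changes the weight by a factor $\approx1$. Hence the formula holds with an extra factor $\PP[\mathcal X_0]$ on the right. In particular each pair is covered with probability $O(p)$, so $\PP[\mathcal X_0]\approx1$.
\end{proof}

Part (b) below is a version of the couplings in~\cite{KV,DFRS}.

\begin{cor}\label{c:cpl}
The following hold, also after conditioning on the presence of at most $\ell^5$ edges and removing them from $G$ and $\Gamma$.
\begin{enumerate}[(a),nosep]
\item If $e(F)\le\ell^5$, then $\PP[F\subseteq G]\le((1+O(\ell^{-2}))p)^{e(F)}$.
\item There is a coupling in which, except with probability $\exp(-n^\kappa)$, $G$ contains a binomial random subgraph $G^-$ of $\Gamma$ with edge probability $\approx p$.
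\end{enumerate}
\end{cor}

\begin{proof}
For (a), apply Lemma~\ref{l:sw} one edge at a time. For (b), reveal the edges of $G$ in random order until a fraction $\ell^{-2}$ remains. Except with probability $\exp(-n^\kappa)$, the unrevealed degrees stay $\approx$ equal. While they do, the next edge is any given available pair with probability at least $(1-O(\ell^{-2}))/\binom n2$. So each step can be coupled with an independent attempt that, with probability $1-O(\ell^{-2})$, proposes a uniformly random pair, which is accepted if it is available. Let $G^-$ consist of the pairs of $\Gamma$ among a Poisson number of proposals, with a suitable mean $\approx p\binom n2$.
\end{proof}

\section{The Local Structure}\label{s:loc}

The \emph{children} of an extension $Y$ are the extensions of the edges of $Y$, except those with the same vertex set as $Y$. A family of extensions of a pair is \emph{clean} if, when its members, their children and their grandchildren are listed generation by generation, the interior of each avoids all vertices listed before it. We fix a largest clean family for each pair and call its members clean. A clean extension is \emph{typical} if every edge $f$ of it and of its children has $\ext_G(f)=D\pm\ell^{4/5}$.

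The next lemma consists of extension estimates in the style of Spencer~\cite{Sp}.

\begin{lem}\label{l:loc}
There is a constant $K_0$ such that w.v.h.p.\ $G$ has the following properties.
\begin{enumerate}[label=\textup{(L\arabic*)},nosep]
\item Every pair has at most $K_0D$ extensions, and all but $O(1)$ of them are clean.
\item For distinct pairs $e,e'$, only $O(1)$ extensions of $e$ share an edge with an extension of $e'$. Every edge of $G$ lies in extensions of $O(1)$ edges of $E$.
\item Every spanning subgraph $H$ of $K_q-e$ has $O(n^{q-2}p^{e(H)})$ embeddings with a given image of $e$. Every vertex lies in $\approx npD/(q-1)$ cliques.
\item All but $O(\ell^{1/2})$ extensions of every pair are typical.
\item At every vertex, all but $n^{1-\kappa}$ pairs have at least $D/2$ extensions.
\item Any two vertices, possibly equal, are the ends of at least $n^4p^5/2$ paths of length five. Every set of $\Omega(n)$ vertices spans $\Omega(n^2p)$ edges. For all $v,y$, only $O(np/\ell^3)$ neighbours of $v$ are non-neighbours of $y$ in $\Gamma$.
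\end{enumerate}
Moreover, \textup{(L1)} holds w.v.h.p.\ for any random graph that contains each bounded graph $F$ with probability $O(p^{e(F)})$, and each clique-free $F$ with $O(\ell)$ edges with probability at most $(6p)^{e(F)}$.
\end{lem}

\begin{proof}
\emph{(L1) and (L2).} Start with at most four vertices and their pairs. List the extensions of these pairs, and then two further generations. Skip an extension if all its edges have been seen. Call a step \emph{degenerate} if it has an unseen edge and $i\ge3$ seen vertices. In a first-moment count of a bounded sequence of steps, every step contributes a factor $O(D)$. A degenerate step contributes $O(n^{q-i}p^{m-\binom i2})$ if $i<q$ and $O(p)$ if $i=q$, so at most $n^{-\kappa}$ by~\eqref{e:bal}.

Any $j$ degenerate steps are witnessed by $O(j)$ steps: keep their ancestors, and for each keep a step containing a third seen vertex, with its ancestors. For constant $j$, the expected number of witnesses is at most $\ell^{O(1)}n^{-\kappa j}$. So w.v.h.p.\ there are $O(1)$ degenerate steps.

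Start from a pair $e$. Discard the extensions of $e$ that are skipped or lead to a step whose interior meets a degenerate step. The interior of a skipped one lies within the degenerate steps, so only $O(1)$ are discarded. The rest form a clean family. Clean extensions have disjoint interiors, and there are $y$ such extensions with probability at most $(6^{m-1}D)^y/y!$. This proves (L1) under the stated hypotheses, which $G$ satisfies by Corollary~\ref{c:cpl}(a). In particular, a vertex lies in the interior of $O(1)$ extensions of a given pair.

Starting from $e\cup e'$ gives the first part of (L2), since a shared edge forces a third seen vertex. For the second part, fix an edge $f$. If it lies in extensions of sufficiently many edges of $E$, we can list any given constant number of these extensions, each bringing a new vertex. Such a step is either degenerate, or its edge of $E$ contains a new vertex and it contributes $O(D\ell/(np))$. The same first-moment count applies.

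\emph{(L3).} The case $H=K_q-e$ is (L1). Let $X$ be one of the other counts, and $\mu$ its expectation in $G(n,p)$. By~\eqref{e:bal}, every rooted subgraph with a non-root vertex has expectation at least $n^\kappa$. In $X^j$ with $j=\lceil\ell^4\rceil$, the copies that reuse a non-root vertex therefore contribute at most $\ell^{O(1)}n^{-\kappa}\mu$ to each factor. Thus $\EE X^j\le((1+O(\ell^{-2}))\mu)^j$, which gives the upper bounds. The lower bound for cliques at a vertex is Janson's inequality in $G^-$.

\emph{(L4).} Let $j=\lceil\ell^{1/2}\rceil$, and suppose that $2j$ clean extensions of $e$ are not typical. Then there are $j$ chains of at most two extensions, disjoint outside $e$, that lead to edges $f_1,\dots,f_j$ whose extension counts are all too large or all too small. The expected number of unions $F$ of such chains, with the $f_i$ marked, is $O(D)^{2j}$.

Condition on $F\subseteq G$, and count the extensions of the $f_i$ whose interiors avoid $F$. Their mean number in $G^-$ is $\approx jD$, and $\Delta\le n^{-\kappa}$ in Janson's inequality, by the estimate for degenerate steps. By cleanness, either there are at most $j(D-\ell^{4/5})$ of them, or at least $j(D+\ell^{4/5}-1)$ of them have disjoint interiors. Janson's inequality and factorial moments bound both probabilities by $\exp(-\Omega(j\ell^{3/5}))$. As $j\ell^{3/5}\gg\ell$, this proves (L4).

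\emph{(L5) and (L6).} By Janson's inequality, $j=\lceil\ell\rceil$ given pairs all have fewer than $D/2$ extensions with probability at most $e^{-jD/10}$. Factorial moments give (L5). The three parts of (L6) follow, in turn, from Janson's inequality in $G^-$, Chernoff's inequality in $G^-$, and factorial moments.
\end{proof}

By (L3), any two vertices have $O(np^2)$ common neighbours.

\section{Sprinkling Cliques}\label{s:spr}

Choose a constant $\theta>0$ that is small in terms of $\xi$ and the constants of Lemma~\ref{l:loc}, and put $\gamma=\theta/D$. Let $\mathcal D$ be the class of graphs in which every edge lies in at most $K_0D$ cliques. Define
\[
\Xi(H)=\sum_{M}(-\gamma)^{|M|},
\]
where the sum is over all packings of $H$.

\begin{lem}[Shearer's measure]\label{l:sh}
For $G\in\mathcal D$, the numbers $\gamma^{|R|}\Xi(G-\partial R)$ form a probability distribution on the packings $R$ of $G$. Under it, $\PP[S\subseteq R]=\gamma^{|S|}$ for every packing $S$ of $G$.
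\end{lem}

\begin{proof}
For $e\in H\subseteq G$ we have $\Xi(H)=\Xi(H-e)-\gamma\sum_{T\ni e}\Xi(H-T)$. Induction gives $\Xi(H-T)\le2^{m-1}\Xi(H-e)$ and hence $\Xi(H)\ge\Xi(H-e)/2>0$, provided that $2^mK_0\theta\le1$. Expanding $\Xi$ shows that $\sum_R\gamma^{|R|}\Xi(H-\partial R)=1$ for every $H$. Apply this to $G$ and to $G-\partial S$.
\end{proof}

Draw $R$ from this distribution and put $G_0=G-\partial R$. (If $G\notin\mathcal D$, take $R=\emptyset$.) The product formula has a useful consequence. Given $G$, the restrictions of $R$ to several families of cliques are independent whenever cliques from different families are edge-disjoint.

A \emph{thinning of rate $a$} keeps a random set of edges from each clique of $R$, independently, so that each edge is kept with probability $a=\Theta(1)$. If $H$ is the resulting graph, put $D_H=(a\theta)^{m-1}D$. For $H=G_0$ put $D_H=(1-\theta)^{m-1}D$. An edge $f$ is \emph{$H$-regular} if $\ext_G(f)=D\pm\ell^{4/5}$ and $\ext_H(f)=D_H\pm K\ell^{4/5}$, where $K$ is a large constant.

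\begin{lem}\label{l:thin}
Let $H$ be $G_0$ or a thinning. Then w.v.h.p.\ the following hold.
\begin{enumerate}[(a),nosep]
\item For every pair, all but $O(\ell^{1/2})$ of its extensions in $G$ consist of $H$-regular edges.
\item At each vertex, $O(\ell^{-1/5}np)$ edges of $G$ are not $H$-regular, and they lie in $O(\ell^{1/2}np)$ cliques in total.
\item At each vertex, all but $n^{1-\kappa}$ pairs have at least $D_H/4$ extensions in $H$.
\item Every pair $e$ has $\ext_{G_0}(e)\ge\ext_G(e)-\xi D$. Every set of $\Omega(n)$ vertices spans $\Omega(n^2p)$ edges of $G_0$. All degrees of $R$ are $\approx\theta np/(q-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $G$ as in Lemma~\ref{l:loc}, and let $Y$ be a typical extension of a pair $f$. Let $\chi_Y$ indicate that every edge of $Y$ is kept by one of its children in $R$. For $H=G_0$, let it indicate that no child of $Y$ is in $R$. Here a child is identified with the clique that it spans. The children on one edge exclude each other, and children on different edges are edge-disjoint. So the $\chi_Y$ are independent, with means $D_H/D\pm O(\ell^{-1/5})$. Also $\chi_Y$ is the indicator of $Y\subseteq H$ unless $Y+f\in R$, which happens for at most one $Y$. Thus
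\begin{equation}\label{e:chi}
\ext_H(f)=\textstyle\sum_Y\chi_Y\pm O(\ell^{1/2}).
\end{equation}

For (a), apply the same argument to the edges $f$ of a typical extension of a pair $e$. Each $\ext_H(f)$ is within $2$ of a sum of independent indicators determined by the grandchildren of that extension. All these sums are in the required range except with probability $\exp(-\Omega(\ell^{3/5}))$, independently for different typical extensions of $e$. So w.v.h.p.\ at most $\ell^{1/2}$ of them fail.

A clique containing an irregular edge at $v$ gives an extension of another edge at $v$. Hence (a) gives the second bound in (b). By (L3), the regular edges at $v$ then account for $(1-O(\ell^{-1/2}))npD$ extensions, and this gives the first bound.

If $\ext_G(f)\ge D/2$, then the sum in~\eqref{e:chi} is below $D_H/3$ with probability at most $n^{-\kappa}$. By (L3), an edge lies in extensions of $O(D/p)$ pairs, so these events have dependency degree $\ell^{O(1)}/p\le n^{1/2+o(1)}$. Now (c) follows from (L5) and bounded dependence.

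For $H=G_0$ each $\chi_Y$ vanishes with probability $O(\theta)$, so the first part of (d) follows from~\eqref{e:chi} when $\theta$ is small. Each edge survives in $G_0$ with probability at least $1/2$, and each clique lies in $R$ with probability $\gamma$. These events have dependency degree $O(D^2)$, so the other parts follow from (L6) and (L3).
\end{proof}

\begin{lem}\label{l:unif}
Resample $R$, given $G_0$, as a uniformly random packing of $\Gamma-G_0$ with the same degrees. This changes the law of $(G_0,R)$ by $O(n^{-A})$ in total variation.
\end{lem}

\begin{proof}
On $\{G\in\mathcal D\}$, the probability of $(G_0,R)$ is proportional to $\gamma^{|R|}\Xi(G_0)$, and $G_0$ determines $|R|$. So the original $R$ is the resampled one conditioned on $G_0+\partial R\in\mathcal D$. It suffices to show that this event holds w.v.h.p.\ after resampling. We verify the last hypothesis of Lemma~\ref{l:loc}, on the event that $R$ has the degrees in Lemma~\ref{l:thin}(d).

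A graph $F_0$ lies in $G_0$ with probability at most $(2p)^{e(F_0)}$. If $F_1\subseteq\partial R$, group its edges by the clique of $R$ that covers them. By Lemma~\ref{l:sw}, given $G_0$, a single edge costs a factor at most $p$, and a group on $i$ vertices costs $O(pn^{2-i})$. For a group of $j\ge2$ edges this is $O(p^j)$, and by~\eqref{e:bal} it is at most $n^{-\kappa}p^j$ unless the group is a whole clique. Summing over groupings gives $O(p^{e(F_1)})$ for bounded $F_1$, and at most $2p^{e(F_1)}$ for clique-free $F_1$ with $O(\ell)$ edges. Now sum over the partitions $F=F_0+F_1$.
\end{proof}

From now on $R$ is the resampled packing and $G=G_0+\partial R$. Lemmas~\ref{l:loc} and~\ref{l:thin} remain valid.

We label the cliques of $R$ independently, using a constant $I$ chosen in Section~\ref{s:main}. For $i=1,2$, a clique is a \emph{base clique} of type $i$ with probability $1/8$. For $i\in[I+1]$, it belongs to \emph{bulk} $i$ with probability $1/(4I+4)$. Otherwise it is unlabelled. A base clique receives a uniformly random edge as its \emph{base}, and its other $q-2$ vertices, in random order, form its \emph{tip}. The bases of type $i$ form a graph $H_i$, which is a thinning.

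\begin{lem}\label{l:tip}
Condition on $G_0$, on some of the bulks, and on all base cliques except for the tips of $s\le\ell^3$ of them. Suppose that the remaining degrees of $R$ are $\approx$ equal and of order $np$. Then these tips take any given values with probability $O(n^{2-q})^s$.
\end{lem}

\begin{proof}
The probability of a choice of tips is proportional to the probability that a uniformly random packing with the remaining degrees contains the $s$ resulting cliques. By Lemma~\ref{l:sw}, this is the same for all valid choices up to a factor $2^s$. There are at least $(n^{q-2}/2)^s$ valid choices.
\end{proof}

\section{The Demands}\label{s:dem}

\begin{lem}\label{l:dem}
For every constant $J$, w.v.h.p.\ the following can be chosen as a function of $G_0$ and $H_1$.
\begin{enumerate}[(a),nosep]
\item A partition of $G_0+E$ into a leave as in Theorem~\ref{t:tech}, a decomposable graph, and divisible graphs called \emph{demands}, whose size is bounded in terms of $q$.
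\item For each edge of a demand, $J$ \emph{reserved} extensions in $H_1$, all of them edge-disjoint.
\end{enumerate}
Every vertex lies in $O(\delta np)$ demands and reserved extensions.
\end{lem}

\begin{proof}
Call an edge of $G_0+E$ \emph{low} if it has fewer than $\xi D$ extensions in $G_0$. By Lemma~\ref{l:thin}(d), there are at most $Z$ low edges. We prove existence with their number in place of $Z$. This is a property of $(G_0,H_1)$, so we may then take the first valid choice in a fixed order.

For an edge $f$ of $G_0+H_1+E$, let $\cN(f)$ be the set of other edges that lie with $f$ in a clique of this graph having at most one edge of $E$. By (L1) and (L2), $|\cN(f)|=O(D)$, and two edges lie in $O(1)$ such cliques. Call a graph $X$ \emph{$\rho$-sparse} if $\Delta(X)=O(\rho np)$ and $|X\cap\cN(f)|=O(\rho D)$ for all $f$. We always apply Lemma~\ref{l:sel} with the stars and the sets $\cN(f)$ as test sets. When the resources are cliques, we use the sets of cliques that meet these.

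\emph{Step 1: exceptional edges.} Take a maximal $L_0\subseteq G_0$ with $\deg_{L_0}(v)\le b_v$ for all $v$ and with no two edges in a common $\cN(f)$. The last condition excludes $O(nD^2)$ edges. So by Lemma~\ref{l:thin}(d), $\deg_{L_0}(v)=b_v$ for all but $\eps'n$ vertices, where $\eps'$ is as small as we like. Put $L_0$ and the low edges into the leave.

Let $X_0$ consist of $L_0$, $E$, and the edges of $G_0$ that are not both $G_0$-regular and $H_1$-regular. It contains the low edges, and it is $\ell^{-1/5}$-sparse by Lemma~\ref{l:thin} and (L2). Every edge of $X_0$ outside the leave has at least $\xi D/2$ extensions in $G_0-X_0$. Let it request a uniformly random one. Lemma~\ref{l:sel} covers all these edges by edge-disjoint cliques with $\ell^{-1/5}$-sparse union. Delete these cliques and $X_0$. In the remaining graph $G_2\subseteq G_0$, every edge has $D_{G_0}\pm O(\ell^{4/5})$ extensions.

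\emph{Step 2: the nibble.} Put each edge of $G_2$ into a set $X$ independently with probability $\delta$. We require $|X\cap\cN(f)|=O(\delta D)$ for all $f$. We also require each $f\in G_2$ to have at least $\delta^{m-1}D_{G_0}/2$ extensions in $X$, and $(1-\delta)^{m-1}D_{G_0}\pm O(\ell^{4/5})$ extensions in $G_2-X$. Each requirement fails with probability $\exp(-\Omega(\ell^{3/5}))$ and depends on $O(D^2)$ others, so the Local Lemma provides such an $X$. Each edge $f$ of $G_2$ at a vertex $v$ has $\Omega(D)$ members of $\cN(f)$ at $v$. Double counting therefore shows that $X$ is $\delta$-sparse.

Apply Theorem~\ref{t:nib} with $V$ the edge set of $G_2-X$. Let $\cG_1$ consist of the cliques of $G_2-X$, and $\cG_2$ of the cliques of $G_2$ with exactly one edge outside $X$. We obtain a packing $M$ of $G_2$ with leave $L_1\subseteq X$.

\emph{Step 3: connectors.} The \emph{residue} of a multigraph consists of its degrees modulo $q-1$ and its number of edges modulo $m$. A \emph{connector} for a formal edge $ab$, possibly a loop, is a path of length five from $a$ to $b$ whose edges lie in distinct cliques of $M$. Its \emph{plus part} consists of the first, third and fifth edges, together with the cliques of the second and fourth edges with those two edges removed. The rest of the five cliques is its \emph{minus part}. These parts have the residues of $+ab$ and $-ab$.

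Any formal multigraph of maximum degree $\rho np$, with $\rho=o(1)$, can be given connectors with disjoint sets of cliques. To see this, note that $\Delta(G-\partial M)\le2\theta np$. Between given ends, a given edge is the first edge of $O(n^3p^4)$ paths, the second edge of $O(n^2p^3)$, and the third edge of $O(n^2p^4)$. So $O(\theta n^4p^5)$ paths use an edge outside $\partial M$. The codegree bound also shows that $O(n^3p^4)$ paths have two edges in one clique of $M$. By (L6), there are $\Omega(n^4p^5)$ connectors. If each formal edge requests a uniformly random connector, then a given edge is used with total probability
\[
O\Big(\frac{\rho np\cdot n^3p^4+\rho(np)^2\cdot n^2p^3+\rho n^2p\cdot n^2p^4}{n^4p^5}\Big)=O(\rho).
\]
Hence Lemma~\ref{l:sel} applies. This remains true after deleting a subpacking of maximum degree $o(np)$ from $M$.

Choose bounded integers $b'_v\ge0$ congruent to $\deg_{L_1}(v)$ modulo $q-1$, with $\sum b'_v\equiv2e(L_1)$ modulo $q(q-1)$. We can take $b'_v=0$ whenever $(q-1)\mid\deg_{L_1}(v)$, with at most one exception, and with none if $L_1$ is divisible. Any formal multigraph with these degrees has the residue of $L_1$. Give it connectors, put their plus parts into the leave, and add their minus parts to $L_1$. The resulting graph $L$ is divisible and $\delta$-sparse. We used $O(\eps'n+Z)$ connectors, with maximum degree $O(\ell^{1/2})$, so the leave is as required.

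\emph{Step 4: cutting.} List each vertex $v$ exactly $\deg_L(v)/(q-1)$ times, and split the list into $q$-tuples. Regard each tuple as a formal clique, allowing loops. The sum $L'$ of these cliques has the same degrees as $L$. So $L+L'$ splits into closed walks $v_0v_1\dots v_{2k}$ that alternate between $L$ and $L'$. Give the edges of $L$ the sign $+$ and those of $L'$ the sign $-$. The formal chords $v_iv_{2k-1-i}$, for $1\le i\le k-2$, cut such a walk into alternating closed walks of length at most four, each chord appearing once with each sign.

Give connectors to the edges of $L'$ and to the chords, using unused cliques of $M$. The plus parts for one formal clique make a demand. Each short alternating walk makes a demand, consisting of its edges of $L$ and the appropriate parts of its connectors. All demands are divisible, and their union is $\delta$-sparse.

\emph{Step 5: reserving.} Every demand edge lies in $G_2$, so it has $\Omega(D)$ extensions in $H_1$. Let it make $J$ requests for a uniformly random one. By sparseness, each edge of $H_1$ is requested with total probability $O(\delta)$. Lemma~\ref{l:sel} finishes the proof.
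\end{proof}

\section{Flat Decompositions}\label{s:flat}

Fix one bulk. Its \emph{past} consists of $G_0$, the base cliques and the earlier bulks. Given the past, the remaining cliques form a uniformly random packing $R'$ of a host, with given degrees $s_v$. W.v.h.p.\ all $s_v\approx s$ for some $s=\Theta(np)$, and we then call the past \emph{regular}. Each clique of $R'$ lies in our bulk independently with a constant probability $a_0\le1/2$.

Give each clique of the bulk an independent uniform stamp in $[0,1]$. For $\lambda\in[0,1]^n$, let $M(\lambda)$ consist of those cliques $T$ of the bulk whose stamp is at most $\exp(\sum_{v\in T}(\lambda_v-1))$. We only use vectors $\lambda$ that are determined by the past and whose coordinates differ by $O(\ell^{-2})$. Thus $T\in R'$ lies in $M=M(\lambda)$ with a probability $a_T\approx a$, for some $a\le1/2$ of constant order. Put
\[
h=as,\qquad p_1=(q-1)h/n,\qquad D_1=D(p_1),\qquad B=\partial M .
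\]

Let $\Phi(B)$ be the number of decompositions of $B$, and let $\pi_B(T)=\Phi(B-T)/\Phi(B)$ for a clique $T$ of $B$. The probability of a given value of $M$ is $\prod_{T\in M}a_T$ times a sum over the possible packings $R'-M$. Both factors depend only on $B$, the first because $a_T$ is a product over the vertices of $T$. Hence
\begin{equation}\label{e:post}
\text{given the past and $B$, the packing $M$ is a uniformly random decomposition of $B$.}
\end{equation}

\begin{definition}
The graph $B$ is \emph{good} if it has the following properties.
\begin{enumerate}[label=(G\arabic*),nosep]
\item Its degrees are $\approx np_1$, it satisfies the embedding bounds in (L3), and each vertex lies in the interior of $O(1)$ extensions of any pair.
\item At each vertex, all but $n^{1-\kappa}$ pairs have $\Omega(D)$ extensions in $B$.
\item For each vertex $v$, summing over the cliques $T\ni v$ of $B$, we have $\sum_T|\pi_B(T)-1/D_1|=O(\ell^{-1/(8m)}np)$.
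\end{enumerate}
\end{definition}

\begin{lem}\label{l:flat}
W.v.h.p.\ $B$ is good.
\end{lem}

\begin{proof}
Put $\beta=\ell^{-1/(4m)}$. Independently mark each clique of $M$ at one of its vertices, with probability $\beta$ for each vertex, and otherwise leave it unmarked. Let $S_v$ be the set of cliques marked at $v$, let $S=\bigcup S_v$, and put $t=|M|$. Define
\[
g_v=\log\frac{\Phi(B)}{\Phi(B-\partial S_v)},\qquad g=\log\frac{\Phi(B)}{\Phi(B-\partial S)} .
\]

Both $B$ and $B-\partial S$ lie between two thinnings with $\approx$ equal rates, taken from a fixed list of $O(\ell^2)$ thinnings. So (G1) and (G2) follow from Chernoff's inequality and Lemmas~\ref{l:loc} and~\ref{l:thin}. Lemma~\ref{l:thin}(b) also shows that every vertex lies in at most $(1+O(\beta^2))hD_1$ cliques of $B$. Likewise, an edge of $B-\partial S$ lies on average in at most $(1+O(\beta^2))(1-q\beta)^{m-1}D_1$ of its cliques. It remains to prove (G3).

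\emph{Step 1: w.v.h.p.\ $g\ge q\beta t\log D_1-O(\beta^2t)$.} Let $M_0$ be a packing of size $t$ with degrees $\approx h$. Order it so that every initial segment leaves $\approx$ equal degrees in $R'$; a random order does this. Writing $t^*=|R'|$ and applying Lemma~\ref{l:sw} repeatedly, we get
\[
\PP[M=M_0]\le e^{O(t/\ell^2)}a^t(1-a)^{t^*-t}\prod_{i<t}\frac{t^*-i}{\binom nq}\le e^{O(t/\ell^2)}\,t!\binom nq^{-t}.
\]
There are at most $(e\binom n2/(mt))^{mt}$ graphs with $mt$ edges. Summing over those with few decompositions shows that w.v.h.p.
\begin{equation}\label{e:low}
\log\Phi(B)\ge t\big(\log D_1-m+1-O(1/\ell)\big).
\end{equation}

For an upper bound, let $B'\subseteq G$ have $mt'$ edges, each lying on average in at most $d=\Theta(\ell)$ cliques. Give the edges independent uniform priorities, and reveal a uniformly random decomposition in decreasing order of priority. An edge $e$ of priority $x$ comes first in its clique with probability $x^{m-1}$. Any other clean extension of $e$ meets $m-1$ further cliques of the decomposition, so it is still possible with probability at most $x^{m(m-1)}$. The chain rule for entropy and Jensen's inequality give
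\begin{align*}
\log\Phi(B')&\le\sum_{e\in B'}\int_0^1x^{m-1}\log\big(O(1)+\ext_{B'}(e)x^{m(m-1)}\big)\,dx\\
&\le t'\int_0^1\log\big(O(1)+dy^{m-1}\big)\,dy\le t'\big(\log d-m+1+O(\beta^2)\big).
\end{align*}
Apply this to $B'=B-\partial S$, where $t'\approx(1-q\beta)t$, and subtract from~\eqref{e:low}. The terms $\pm(m-1)q\beta t$ cancel, which gives the claim.

\emph{Step 2: w.v.h.p.\ $|g_v-g_y|=O(np/\ell)$ for all $v,y$.} For any packing $P$ define
\[
F(P)=\min_{P'\subseteq P}\big(\log\Phi(\partial P')+(q+1)\ell\,|P-P'|\big).
\]
Adding a clique never decreases $\Phi$. Hence $F(P)\le F(P+T)\le F(P)+(q+1)\ell$. Suppose that $P$ is a uniformly random decomposition of $\partial P$. Then it contains a given packing $X$ with probability $\Phi(\partial P-\partial X)/\Phi(\partial P)$, and so
\[
\PP\big[F(P)<\log\Phi(\partial P)-\ell^2\big]\le e^{-\ell^2}\sum_Xn^{-(q+1)|X|}\le2e^{-\ell^2}.
\]
The argument for~\eqref{e:post} also applies to $M-S_v$ and $M-S_y$. It therefore suffices to compare their values of $F$.

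Call a clique of $R'$ at $v$ \emph{free} if it avoids $y$ and each of its other vertices $x$ has $xy\in\Gamma-G$. Define free cliques at $y$ symmetrically. By (L6) and the codegree bound, $O(np/\ell^2)$ cliques at $v$ or $y$ are not free. Deleting $v$ and $y$ from the free cliques leaves disjoint $(q-1)$-sets, each of which can be attached to either vertex. Condition on these sets, on the rest of $R'$, and on which cliques avoiding $v$ and $y$ lie in $M$. The sets attached to $v$ then form a uniformly random subfamily of a fixed size, which is $\approx$ half the total.

Consider the following experiment. Retain the cliques of $M$ that avoid $v$ and $y$. Attach each $(q-1)$-set to $v$ or $y$ by a fair coin, and keep it with probability $(1-\beta)a$ or $a$, respectively. The outcome can be coupled with $M-S_v$ so that w.v.h.p.\ they differ in $O(np/\ell^2)$ cliques. By McDiarmid's inequality, its value of $F$ is w.v.h.p.\ within $np/\ell$ of the mean. The experiment for $M-S_y$ is obtained by exchanging $v$ and $y$, so it has the same mean. This proves the claim.

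\emph{Step 3: entropy.} Since $0\le g_v,g\le n^3$, the bounds of Steps 1 and 2 hold w.v.h.p.\ for the conditional expectations given the past and $B$. Fix such a $B$, let $h_v=\deg_B(v)/(q-1)\approx h$, and write $\mathsf H$ for entropy. By~\eqref{e:post},
\[
\mathsf H(S_v)=h_v\mathsf H(\beta,1-\beta)+\EE g_v,\qquad \mathsf H\big((S_v)_v\big)=t\,\mathsf H(\beta,\dots,\beta,1-q\beta)+\EE g .
\]
We have $\sum h_v=qt$. Subadditivity thus gives $\sum_v\EE g_v\ge\EE g-O(\beta^2t)$. By Steps 1 and 2, \emph{every} vertex satisfies $\EE g_v\ge\beta h_v\log D_1-O(\beta^2h)$.

A clique $T\ni v$ lies in $S_v$ with probability $\beta\pi_B(T)$, and $\sum_{T\ni v}\pi_B(T)=h_v$. Subadditivity again gives $\mathsf H(S_v)\le\sum_{T\ni v}\beta\pi_B(T)\log\frac e{\beta\pi_B(T)}$. Since $\mathsf H(\beta,1-\beta)\ge\beta\log(e/\beta)-\beta^2$, we obtain
\[
\sum_{T\ni v}\pi_B(T)\log\frac1{\pi_B(T)}\ge h_v\big(\log D_1-O(\beta)\big).
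\]
So the distribution $\pi_B(T)/h_v$ has entropy at least $\log(h_vD_1)-O(\beta)$, on a set of at most $(1+O(\beta^2))h_vD_1$ cliques. That set therefore has size $(1\pm O(\beta))h_vD_1$, and Pinsker's inequality puts the distribution within $O(\sqrt\beta)$ of uniform. This is (G3).
\end{proof}

\section{Absorbing by Resampling}\label{s:abs}

\subsection{Balanced Measures}

A family of multigraphs on $[n]$ is \emph{closed} if adding any clique to a member gives a member. Let $W$ be a bounded set of vertices, called \emph{anchors}. A probability measure $\nu$ on good graphs is \emph{$\eta$-balanced at $W$} if
\begin{equation}\label{e:balanced}
\sum_B\operatorname*{avg}_T\big|\nu(B)-p_1^{-m}\nu(B+T)\big|\le\eta .
\end{equation}
Here $B$ ranges over all multigraphs. We require~\eqref{e:balanced} when $T$ ranges over all cliques of $K_n$, and also when it ranges over the cliques through any one anchor.

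A \emph{pattern} is a bounded divisible graph $U$ whose vertices are the anchors and some abstract \emph{free} vertices, and in which no two anchors are adjacent. For a map $x$ from the free vertices to $[n]$, let $U(x)$ be the image of $U$.

\begin{lem}\label{l:script}
Let $\nu$ be $\eta$-balanced at $W$ and supported on a closed family $\cE$, and let $U$ be a pattern. If $B$ has law $\nu$ and $x$ is uniform and independent of $B$, then $B+U(x)\notin\cE$ with probability $O(\eta+n^{-\kappa})$.
\end{lem}

\begin{proof}
Split the edges of $U$ at each anchor into groups of $q-1$, and subtract the cliques spanned by these groups. What remains is a divisible weighted graph on the free vertices. By Theorem~\ref{t:int}, after adding $q+2$ new free vertices, we obtain an identity of multigraphs
\[
U+\sum Q^-=\sum Q^+ .
\]
It involves boundedly many cliques, each containing at most one anchor. Call the vertices used so far \emph{old}.

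For a multigraph $X$ on the old vertices, let $\nabla X$ be obtained by replacing each edge with an extension of it on new interior vertices. This extension is the \emph{anti-edge} of that edge. We can delete $\nabla Q$ from a graph by a sequence of clique moves. First add $Q$. Then, for each edge of $Q$, delete the clique formed by that edge and its anti-edge, starting with the edges at the anchor if there is one. The reverse sequence adds $\nabla Q$. Starting from $\nabla U$, add all the $\nabla Q^-$ and then delete all the $\nabla Q^+$. This gives graphs $P_0=\nabla U,P_1,\dots,P_k=\emptyset$, where $k=O(1)$ and consecutive graphs differ by one clique with at most one anchor.

Let $N$ be the number of non-anchor vertices involved, and let $\phi$ range over their injections into $[n]-W$. Consider one move, with smaller graph $P$ and moved clique $T_0$, and let $j\in\{q-1,q\}$ be the number of non-anchors in $T_0$. We claim that, for every subgraph $B$ of a good graph and every clique $T$,
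\begin{equation}\label{e:count}
\#\{\phi:\phi P\subseteq B,\ \phi T_0=T\}=O\big(n^{N-j}p^{e(P)}\big).
\end{equation}
Indeed, $P=\nabla X+Q'$, where $Q'$ is a subgraph of one clique $Q$. If $T_0=Q$, then $Q'$ is empty. Otherwise $T_0$ consists of an edge $uv$ of $Q$ and its anti-edge. Then $uv\notin Q'$, and by the order of the moves $Q'$ has no edge at an anchor other than $u$ or $v$. Embed $Q'$ using (G1) at the pair $uv$, and then the other old vertices arbitrarily. Embed the anti-edges one at a time using (G1), and finally any unused vertices. This proves~\eqref{e:count}.

Put $f(B)=\nu(B)p_1^{-e(B)}$. For each move, substitute $B=B_*+\phi P$ and apply~\eqref{e:count} and~\eqref{e:balanced}. Nonzero terms occur only when $B$ or $B+T$ is good. We get
\[
\sum_{B_*,\phi}p_1^{e(B_*)}\big|f(B_*+\phi P_i)-f(B_*+\phi P_{i+1})\big|=O(\eta n^N).
\]
By the triangle inequality, the same bound holds for $P_0$ and $P_k$. Since $f$ vanishes outside $\cE$,
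\begin{equation}\label{e:tele}
\sum_B\nu(B)\,\#\{\phi:\phi\nabla U\subseteq B,\ B-\phi\nabla U\notin\cE\}=O\big(\eta n^Np^{e(\nabla U)}\big).
\end{equation}

By (G2), all but a fraction $O(n^{-\kappa})$ of the maps $x$ are injective, avoid $W$, and give every edge of $U(x)$ at least $\Omega(D)$ extensions in $B$. By (G1), such an $x$ extends to $\Omega(n^{N-N_0}p^{e(\nabla U)})$ maps $\phi$ with $\phi\nabla U\subseteq B$, where $N_0$ is the number of free vertices of $U$. For each of them, $B+U(x)$ is obtained from $B-\phi\nabla U$ by adding cliques. So if $B+U(x)\notin\cE$, then all these maps are counted in~\eqref{e:tele}. The lemma follows.
\end{proof}

\subsection{Trials and Rounds}

Let $C$ be a bounded divisible graph. A \emph{trial} for $C$ is a choice of edge-disjoint extensions, in $H_1$ or $H_2$, one for each edge of $C$. Its anchors are the vertices of these extensions. Its \emph{unit} $U$ is the union of the corresponding base cliques with their bases deleted. Thus $U$ is the image of a pattern whose free vertices are the tips. The sum of $C$ and these base cliques equals $U$ plus $e(C)$ cliques. So a decomposition of $B+U$ absorbs $C$.

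A \emph{round} consists of one bulk and a family of trials with disjoint sets of base cliques, divided into \emph{blocks} of at most $\ell^2$ trials. It must be determined by the past without reference to the tips of its own trials. Each vertex must be an anchor of $O(\delta np)$ trials.

We schedule a round as follows. Divide the blocks into $\lceil\ell^2\rceil$ batches so that each vertex is an anchor of $O(\delta np/\ell^2)$ trials in each batch; a random division does this. Start from $\lambda=0$, and process the batches, blocks and trials in order. Each trial receives a \emph{window} of $k_1=\lceil\ell^{\sigma/2}\rceil$ steps. In each of these steps, $\lambda_v$ increases by
\[
\epsilon_v=\frac1{n^2p}+\frac{\mathbf 1[v\text{ is an anchor of the trial}]}{np}.
\]
A batch raises each coordinate by $O(\delta k_1/\ell^2)=o(\ell^{-2})$. After each batch, one extra step raises all coordinates to the next multiple of $1/\lceil\ell^2\rceil$.

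Let $B_t=\partial M(\lambda)$ after step $t$. The last of these graphs is the whole bulk. By Lemma~\ref{l:flat}, w.v.h.p.\ they are all good. A trial with unit $U$ \emph{fails} for a closed family $\cE$ if $B_t\in\cE$ at the start of its window, but $B_t+U\notin\cE$ at its end. Put $\zeta=\ell^{-\sigma/20}$.

\begin{lem}\label{l:trial}
Let $S$ be a set of at most $\ell^2$ trials of a round. Condition on a regular past, except for the tips of the trials in $S$, and fix closed families $\cE_j$ for $j\in S$. The probability that all $B_t$ are good and every $j\in S$ fails for $\cE_j$ is at most $\zeta^{|S|}$.
\end{lem}

\begin{proof}
By~\eqref{e:post}, given $B_t$, the earlier graphs are independent of the later graphs and of the unrevealed tips. So $(B_t)$ is a Markov chain.

\emph{The transition probabilities.} Consider a step in a window. Put $\epsilon_T=\sum_{v\in T}\epsilon_v$ and $\mu=h\sum_v\epsilon_v=O(1)$. The parameters $h,p_1,D_1$ before and after the step are $\approx$ equal. Going backwards, we choose a uniformly random decomposition and retain each of its cliques $T$ with probability $e^{-\epsilon_T}$. From a good graph $B'$, the chain therefore stays put with probability $\approx e^{-\mu}$, and moves to $B'-T$ with probability $\approx e^{-\mu}\epsilon_T\pi_{B'}(T)$. By (G3),
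\begin{equation}\label{e:back}
\sum_{T\subseteq B'}\big|\PP[B_t=B'-T\mid B_{t+1}=B']-e^{-\mu}\epsilon_T/D_1\big|=O(\ell^{-1/(8m)}).
\end{equation}

Going forwards from a good graph $B$, condition also on the tips. The rest of $R'$ is a random packing with weights $1-a_T$ and degrees $\approx(1-a)s$. Each of its cliques enters with probability $\approx\epsilon_Ta/(1-a)$, independently, and these probabilities sum to $\approx\mu$. So the chain stays put with probability $\approx e^{-\mu}$. By Lemma~\ref{l:sw}, it adds exactly one given available clique $T$ with probability
\[
\approx e^{-\mu}\epsilon_T\,(q-1)!\,h/n^{q-1}\approx e^{-\mu}\epsilon_Tp_1^m/D_1 .
\]
Only an $O(\ell^{-3})$ fraction of the cliques at any vertex are unavailable. Averaging over the tips gives
\begin{equation}\label{e:forw}
\sum_{T\subseteq K_n}\big|\PP[B_{t+1}=B+T\mid B_t=B]-e^{-\mu}\epsilon_Tp_1^m/D_1\big|=O(\ell^{-2}).
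\end{equation}

\emph{Conditioning on failure.} Suppose that the event in the lemma has probability greater than $\zeta^{|S|}$. Let $\QQ$ be the law conditioned on it. The relative entropy of $\QQ$ with respect to $\PP$ is at most $\iota=|S|\log(1/\zeta)$.

For each step, take the $\QQ$-law of $(B_t,B_{t+1})$. Consider its relative entropy with respect to the $\QQ$-law of $B_t$ followed by a forward $\PP$-step, and with respect to the $\QQ$-law of $B_{t+1}$ followed by a backward $\PP$-step. Call the sum of the two the \emph{cost} of the step. By the chain rule in both directions and convexity, the costs sum to at most $2\iota$. Let $t_j$ be the cheapest step in the window of $j$.

Let $x_j$ be the tips of trial $j$. By Lemma~\ref{l:tip}, given a path of good graphs, the $\PP$-law of $(x_j)_{j\in S}$ is at most $e^{O(|S|)}$ times the uniform law. So under $\QQ$, given the path, its average relative entropy with respect to the uniform law is at most $\iota+O(|S|)$. Relative entropy with respect to a product measure is superadditive. Hence we can choose $j\in S$ such that, with $t=t_j$ and $\nu$ the $\QQ$-law of $B_t$:
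\begin{enumerate}[(i),nosep]
\item step $t$ has cost at most $6\log(1/\zeta)/k_1$;
\item the $\QQ$-law of $(B_t,x_j)$ has relative entropy at most $3\log(1/\zeta)+O(1)$ with respect to the product of $\nu$ and the uniform law.
\end{enumerate}

Let $\nu'$ be the $\QQ$-law of $B_{t+1}$, and put $\eta=\ell^{-\sigma/5}$. By (i) and Pinsker's inequality, $\nu$ followed by a forward step and $\nu'$ followed by a backward step give joint laws within $O(\eta)$ of each other. Comparing them on $\{B_t=B_{t+1}\}$ gives $\|\nu-\nu'\|_1=O(\eta)$. Comparing them on transitions that add one clique, and using~\eqref{e:back} and~\eqref{e:forw}, gives
\[
\sum_{B,T}\frac{\epsilon_Tp_1^m}{D_1}\big|\nu(B)-p_1^{-m}\nu'(B+T)\big|=O(\eta).
\]
We may replace $\nu'$ by $\nu$, because $\sum_{T\subseteq B'}\epsilon_T/D_1=O(1)$ for good $B'$. The coefficient $\epsilon_Tp_1^m/D_1$ is $\Omega(n^{-q})$ for all $T$, and $\Omega(n^{1-q})$ when $T$ contains an anchor. So $\nu$ is $O(\eta)$-balanced at the anchors of $j$.

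Under $\QQ$, trial $j$ fails. As $\cE_j$ is closed, we always have $B_t\in\cE_j$ and $B_t+U_j\notin\cE_j$. By Lemma~\ref{l:script}, the latter event has probability $O(\eta)$ under the product law in (ii). The relative entropy in (ii) is therefore at least $\log(1/\eta)-O(1)=4\log(1/\zeta)-O(1)$. This is a contradiction.
\end{proof}

\section{Proofs of the Main Theorems}\label{s:main}

\subsection{Proof at the Critical Density}

\begin{proof}[Proof of Theorem~\ref{t:tech}]
Let $k_0$ be a large constant, depending on the exponent $\kappa$ in Lemma~\ref{l:thin}(c) for $H_2$. This exponent does not depend on $I$. Apply Lemma~\ref{l:dem} with $J=I+k_0$. The first $I$ reserved extensions of its edges give each demand one trial in each of rounds $1,\dots,I$. The other $k_0$ are \emph{spare}. List the vertices of each demand and of its spare extensions in $w$ positions, allowing repetitions. The constant $w$ does not depend on $I$, and we take $I=w\lceil400/\sigma\rceil$. Round $i$ uses bulk $i$, and its trials will depend only on $G_0$, the bases and the outcomes of earlier rounds.

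\emph{Rounds $1,\dots,I$.} In round $i$, each remaining demand is \emph{owned} by its vertex in position $i$ modulo $w$. Split the trials with a given owner into blocks of size $\lfloor\ell^2\rfloor$, allowing one smaller block. Put $s_0=\lceil3\zeta\ell^2\rceil$. Let $\cE^b$ be the closed family of all $B$ for which $B+\sum U_j$ is decomposable, where the sum is over some set of trials from the first $b$ blocks that omits fewer than $s_0$ trials from each. Initially the bulk lies in $\cE^0$.

Suppose that $B_t\in\cE^{b-1}$ when block $b$ starts, but $B_t\notin\cE^b$ when it ends. Go through the block, and accept trial $j$ if at the end of its window $B_t+U_j$, plus the units accepted earlier in the block, lies in $\cE^{b-1}$. At least $s_0$ trials are rejected. Let $S$ consist of the first $s_0$. Each $j\in S$ fails for the closed family
\[
\cE_j=\Big\{B:\ B+\sum_{j'<j,\ j'\notin S}U_{j'}\in\cE^{b-1}\Big\},
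\]
where $j'$ ranges over the block. For fixed $S$, these families do not depend on the tips in $S$. By Lemma~\ref{l:trial}, the probability that this happens while all $B_t$ are good is at most $\binom{\lfloor\ell^2\rfloor}{s_0}\zeta^{s_0}\le(e/3)^{s_0}=n^{-\omega(1)}$.

So w.v.h.p.\ the bulk, together with some base cliques, absorbs all but fewer than $s_0$ demands from each block. A vertex that owned $y$ demands is left owning at most $4\zeta y+\ell^2$. Every $w$ rounds therefore reduce the maximum number of remaining demands that list a vertex from $y$ to $O(\zeta y+\ell^2)$. After round $I$, this number is at most $\rho np$, where $\rho=\ell^{-10}$.

\emph{Preparing the last round.} Reveal the tips of the spare extensions of the remaining demands. Call the non-base edges of these base cliques \emph{new}. Call a pair \emph{rich} if it has at least $D_{H_2}/4$ extensions in $H_2$. By Lemmas~\ref{l:thin}(c) and~\ref{l:tip}, all $k_0$ spare extensions of a given edge produce a new edge that is not rich with probability $O(n^{-\kappa k_0})$. So w.v.h.p.\ every demand edge $e$ has a spare extension whose new edges are all rich. The sum of $e$ and the base cliques of this extension is a clique plus these new edges. Replace $e$ by them. This preserves divisibility and bounded size, so it suffices to absorb the modified demands.

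By Lemma~\ref{l:tip}, the tip of a base clique places a new edge on a given pair with probability $O(1/n)$ if the pair meets the base, and $O(1/n^2)$ otherwise. Summed over all spare base cliques, this is $O(\rho p)$ for each pair. These bounds multiply over any $\ell$ base cliques, so we may use factorial moments. We draw two conclusions.

First, fix a base clique and its tip, and let $f$ be one of its new edges. By (L3), there are $O(D^2/p)$ pairs with an $H_2$-extension that shares an edge with an $H_2$-extension of $f$. The sum of the bounds above over these pairs is $O(\rho D^2)\le\ell^{-7}$. So w.v.h.p.\ only $o(\ell)$ of them are new edges. By (L1) and (L2), each rich new edge keeps $\Omega(\ell)$ edge-disjoint extensions in $H_2$ that share no edge with an extension of another new edge. Thus every modified demand has $k=\Theta(\ell)$ trials, and all their base cliques are distinct.

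Second, by (L3), a vertex $z$ lies in the interior of an $H_2$-extension of $O(nD)$ pairs. The corresponding sum is $O(\rho Dnp)$, so w.v.h.p.\ at most $np/\ell^2$ of these pairs are new edges. Similarly, $z$ lies in at most $np/\ell^3$ new edges. Hence $z$ is an anchor of $O(np/\ell^2)$ trials.

\emph{Round $I+1$.} Let the $k$ trials of each demand form a block. Let $\cE^b$ be the closed family of all $B$ that become decomposable on adding one suitable unit from each of the first $b$ blocks. If the bulk lies in $\cE^{b-1}$ when block $b$ starts, but not in $\cE^b$ when it ends, then all $k$ trials fail for $\cE^{b-1}$. By Lemma~\ref{l:trial}, this happens with all $B_t$ good with probability at most $\zeta^k=n^{-\omega(1)}$. So w.v.h.p.\ every demand is absorbed.

The unused part of $R$ is already a packing. We have therefore decomposed all of $G+E$ except the leave of Lemma~\ref{l:dem}.
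\end{proof}

\subsection{Larger Densities and Lower Bounds}\label{s:deduce}

\begin{proof}[Proof of Theorem~\ref{t:deg}]
In the setting of Theorem~\ref{t:tech}, Corollary~\ref{c:cpl} and Janson's inequality give
\begin{equation}\label{e:Z}
\EE Z\le\big(e(G)+e(E)\big)\exp\big(-(\varphi(1-2\xi)-o(1))D\big),
\end{equation}
and $\varphi(1-2\xi)\to1$ as $\xi\to0$. Suppose first that $D\le10\cdot2^m\ell$. Then $e(G)=n^{2q/(q+1)+o(1)}$. Theorem~\ref{t:tech}, with $\Gamma=K_n$, $E=\emptyset$ and $\xi$ small, gives both assertions by Markov's inequality.

Otherwise, colour the edges of $G$ independently and uniformly with $N$ colours, where $10\ell\le D(p/N)\le10\cdot2^m\ell$. W.v.h.p.\ all colour degrees are $\approx np/N$. Given the other colour classes, a class is a uniformly random subgraph, with given degrees, of their complement. This complement is a host because $p\le\ell^{-4}$.

Apply Theorem~\ref{t:tech} to the classes in turn, each time taking $E$ to be the previous leave. By~\eqref{e:Z}, we have $Z=0$ with probability $1-O(n^{-2})$ at each stage, so the leaves have maximum degree at most $\ell$. As $N\le n$, a.a.s.\ every stage succeeds. The last class plus its $E$ differs from $G$ by a decomposable graph, so the last leave is as required.
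\end{proof}

\begin{lem}\label{l:lower}
If $G$ is as in Theorem~\ref{t:deg} and $D=(c+o(1))\ell$ with $0<c<\frac{2q}{q+1}$, then a.a.s.\ $n^{2q/(q+1)-c+o(1)}$ edges of $G$ lie in no clique.
\end{lem}

\begin{proof}
By Lemma~\ref{l:sw}, a pair $uv$ is an edge with probability $\approx p$. Given this, reveal $N(u)$. Then query the pairs from $v$ to $N(u)$, and then the pairs inside the common neighbourhood. By Lemma~\ref{l:sw}, each query finds an edge with conditional probability at most some $p_+\approx p$. By Harris's inequality, $uv$ has no extension with probability at least
\[
\Big(1-p_+^{\binom{q-1}2}\Big)^{\binom{d_u}{q-2}}=(1-o(1))e^{-D}.
\]
By Corollary~\ref{c:cpl} and Janson's inequality, $j\in\{1,2\}$ given pairs are all edges with no extension with probability at most $(1+o(1))(pe^{-D})^j$. Chebyshev's inequality shows that the number of such edges is a.a.s.\ $(1+o(1))\binom n2pe^{-D}$.
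\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:reg} and~\ref{t:bin}]
Passing to subsequences, we may assume that the density is always above $\ell^{-4}$ or always at most $\ell^{-4}$. The first case is covered by Theorem~\ref{t:DKP}. In the second, Theorem~\ref{t:reg} follows from Theorem~\ref{t:deg} and Lemma~\ref{l:lower}.

For $G(n,p)$, condition on the degree sequence, which a.a.s.\ satisfies the hypothesis of Theorem~\ref{t:deg}. The residues $b_v$ of any two vertices are asymptotically uniform and independent, so a.a.s.\ $\frac12\sum b_v=(\frac{q-2}4+o(1))n$. Every leave has degree at least $b_v$ at $v$, and contains all edges that lie in no clique. Theorem~\ref{t:deg} and Lemma~\ref{l:lower} now give both parts of Theorem~\ref{t:bin}.
\end{proof}

\section{Concluding Remarks and Further Directions}

We have not analysed the critical window. It is natural to expect that, throughout it, a divisible $G_{n,d}$ is a.a.s.\ decomposable exactly when every edge lies in a clique. Our choice of $R$ may destroy the only clique on an edge, so a proof would have to protect such edges.

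We also leave open the sharp thresholds for other strictly $2$-balanced graphs and for hypergraph cliques. For $r$-uniform hypergraphs, the main missing ingredient appears to be a version of Lemma~\ref{l:flat} at every $(r-1)$-set. Finally, our proof is existential, and it gives no efficient algorithm for finding the decomposition.

\begin{thebibliography}{99}\small
\bibitem{DKP} M. Delcourt, T. Kelly and L. Postle, Clique decompositions in random graphs via refined absorption, arXiv:2402.17857.
\bibitem{DP22} M. Delcourt and L. Postle, Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings, arXiv:2204.08981.
\bibitem{DP24} M. Delcourt and L. Postle, Refined absorption: a new proof of the Existence Conjecture, arXiv:2402.17855.
\bibitem{DS} P. Diaconis and L. Saloff-Coste, Comparison theorems for reversible Markov chains, \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{DFRS} A. Dudek, A. Frieze, A. Ruci\'nski and M. \v Sileikis, Embedding the Erd\H os--R\'enyi hypergraph into the random regular hypergraph and Hamiltonicity, \emph{J. Combin. Theory Ser. B} 122 (2017).
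\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs via iterative absorption, \emph{Mem. Amer. Math. Soc.} 284 (2023).
\bibitem{GJ} J. E. Graver and W. B. Jurkat, The module structure of integral designs, \emph{J. Combin. Theory Ser. A} 15 (1973).
\bibitem{Ja} S. Janson, Large deviations for sums of partly dependent random variables, \emph{Random Structures Algorithms} 24 (2004).
\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.
\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008).
\bibitem{JS} F. Joos and Z. Smith, Fractional clique decompositions in random hypergraphs, arXiv:2609.29943.
\bibitem{Ka} J. Kahn, Asymptotics for Shamir's problem, \emph{Adv. Math.} 422 (2023).
\bibitem{Ke} P. Keevash, The existence of designs, arXiv:1401.3665.
\bibitem{KV} J. H. Kim and V. H. Vu, Sandwiching random graphs: universality between random graph models, \emph{Adv. Math.} 188 (2004).
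\bibitem{LL} N. Linial and Z. Luria, An upper bound on the number of Steiner triple systems, \emph{Random Structures Algorithms} 43 (2013).
\bibitem{MS} G. Mahabaduge and M. Simkin, On fractional triangle decompositions of random graphs, preprint, 2025.
\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A Bayesian proof of the spread lemma, \emph{Random Structures Algorithms} (2025).
\bibitem{Sh} J. B. Shearer, On a problem of Spencer, \emph{Combinatorica} 5 (1985).
\bibitem{Sp} J. Spencer, Counting extensions, \emph{J. Combin. Theory Ser. A} 55 (1990).
\bibitem{Tr} T. Tran, The threshold for fractional clique decompositions of random hypergraphs, via matrix scaling, arXiv:2610.00924.
\bibitem{W73} R. M. Wilson, The necessary conditions for $t$-designs are sufficient for something, \emph{Utilitas Math.} 4 (1973).
\bibitem{W75} R. M. Wilson, An existence theory for pairwise balanced designs III, \emph{J. Combin. Theory Ser. A} 18 (1975).
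\bibitem{Yu} R. Yuster, Combinatorial and computational aspects of graph packing and graph decomposition, \emph{Comput. Sci. Rev.} 1 (2007).
\end{thebibliography}

\end{document}
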